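# Ribbons and acylindrical hyperbolicity in arbitrary Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two conjectures for all Artin groups of finite rank. The first is Godelle's ribbon conjecture. It describes the elements that conjugate one standard parabolic subgroup into another, and so determines the normalizer and commensurator of every parabolic subgroup. The second is the acylindrical hyperbolicity conjecture: every irreducible Artin group of non-spherical type is acylindrically hyperbolic.

## 1. Introduction

Let $(m_{st})$ be a Coxeter matrix on a finite set $S$, with Artin group $A$ and Coxeter group $W$. Two generators are *adjacent* if $3\le m_{st}\le\infty$, and $A$ is *irreducible* if this graph is connected. For $X\subseteq S$, let $A_X$ and $W_X$ be the subgroups generated by $X$. We call $X$ *spherical* if $W_X$ is finite, and then $\Delta_X$ denotes the Garside element of $A_X$.

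For $t\in S$, let $X(t)$ be the component of $X\cup\{t\}$ containing $t$. If $X(t)$ is spherical, define the *elementary ribbon*
$$r_{X,t}=\Delta_{X(t)}\Delta_{X(t)\setminus\{t\}}^{-1}\quad(t\notin X),\qquad r_{X,t}=\Delta_{X(t)}\quad(t\in X).$$
It conjugates $X$ to a subset of $S$, and we regard it as an arrow from $X$ to that subset. Let $\mathrm{Rib}(X,Z)\subseteq A$ be the set of products along paths from $X$ to $Z$ made of these arrows and their inverses. Thus $rXr^{-1}=Z$ for $r\in\mathrm{Rib}(X,Z)$.

**Theorem A.** *Let $A$ be any Artin group, $X,Y\subseteq S$ and $g\in A$. The following are equivalent.*

1. *$gA_Xg^{-1}\subseteq A_Y$.*
2. *For each $s\in X$, some nonzero power of $gsg^{-1}$ lies in $A_Y$.*
3. *$g\in A_Y\cdot\mathrm{Rib}(X,Z)$ for some $Z\subseteq Y$.*

*If $X$ is spherical, they are also equivalent to:*

4. *$g\Delta_X^kg^{-1}\in A_Y$ for some $k\ne0$.*

*Moreover $\{g:gXg^{-1}=Y\}=\mathrm{Rib}(X,Y)$, and the commensurator and normalizer of $A_X$ are*
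$$\mathrm{Com}_A(A_X)=N_A(A_X)=A_X\cdot\mathrm{Rib}(X,X).$$

There are finitely many elementary ribbons, and the centralizer of $A_X$ has finite index in $\mathrm{Rib}(X,X)$. Hence normalizers and centralizers of parabolic subgroups are always finitely generated.

**Theorem B.** *If $A$ is irreducible and $W$ is infinite, then $A$ is acylindrically hyperbolic, and every nontrivial conjugacy class of $A$ is infinite.*

Together with the spherical case [CW], this shows that $A/Z(A)$ is acylindrically hyperbolic for every irreducible Artin group of rank at least two. By [DGO], the groups in Theorem B are SQ-universal and have simple reduced $C^*$-algebras.

### Previous results

For spherical $S$, Theorem A is due to Paris [P] and Godelle [G1]. Godelle extended the ribbon description to FC type [G2] and to two-dimensional groups [G3], and conjectured it in general [G3, Conjectures 1 and 4.2]. Forms of it appear as hypotheses in work on conjugacy stability [Cu] and on the twist conjecture [JMS].

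For the acylindrical hyperbolicity conjecture, see [CMM]. It was known in spherical type (Calvez–Wiest [CW]), in Euclidean type (Calvez [Ca]), in dimension two (Vaskou [V]), and when some $m_{st}$ is infinite (Kato–Oguni [KO], following Charney–Morris-Wright [CM]). Further classes are treated in [Go, Ma]. The general case with all labels finite was open.

Two recent preprints of OpenAI prove the $K(\pi,1)$ conjecture [O1] and the parabolic intersection conjecture [O2]. They also settle the centre conjecture and the word problem. Acylindrical hyperbolicity is recovered in [O2] when some label is infinite.

### Method and credit

We let $A$ act on the derived category of a preprojective algebra. The unfolding used for arbitrary labels is the combinatorial part of a construction of Heng and Licata [HL].

Section 3 uses the method of [O1, O2]: framing objects, harmonic extension over spherical cosets, and lowering of paths. The description of $A_Y$ as the stabilizer of an object is proved in [O2] for a different categorical model. We need a version of the descent that respects stabilizers. We prove it from the start, using a folding inequality and a canonical minimizer in the style of Kempf's instability theory. No result of [O1, O2] is assumed.

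Section 4 uses this descent to reduce Theorem A to Godelle's spherical theorem. Section 5 constructs a metric on $A$ and a line in it with a strong bottleneck property. That argument is inspired by the normal forms of Calvez and Wiest [CW] and the extremal-degree arguments of Brav and Thomas [BT].

### Conventions

We write $A^+$ and $A_T^+$ for positive monoids, $\underline w\in A^+$ for the lift of a reduced word of $w\in W$, and $D_L(w),D_R(w)$ for descent sets. We abbreviate $T\cup\{s\}$ and $T\setminus\{s\}$ to $T+s$ and $T-s$.

By [vdL], $A_X$ is the Artin group on $X$, and $A_X\cap A_Y=A_{X\cap Y}$. For spherical $T$ we use the following facts from [BS, De]. The monoid $A_T^+$ has least common multiples. Every element of $A_T$ has the form $a_1^{-1}a_2$ with $a_1,a_2\in A_T^+$. If $T$ is also connected, then $\{g\in A_T:gTg^{-1}=T\}=\langle\Delta_T\rangle$.

## 2. The categorical action

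Enlarge $S$ to $\hat S=S\sqcup\{o_s:s\in S\}$, with $m_{s,o_s}=\infty$ and all other new labels equal to $2$. Let $V$ have basis $(\alpha_s)_{s\in\hat S}$ and bilinear form $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st})$. The group $W$ acts on $V$ by reflections. We write $\zeta_s$ for the coordinates of $\zeta\in V$, and compare vectors coordinatewise.

**Lemma 2.1.** *Let $\zeta\in V$ and $T\subseteq S$ satisfy $(\zeta,\alpha_t)\ge0$ for all $t\in T$.*

(a) *If $T$ is spherical and $\zeta_s\ge0$ for $s\notin T$, then $\zeta\ge0$.*

(b) *Let $T$ be connected and $\zeta\ge0$. Suppose that $(\zeta,\alpha_t)>0$ for some $t\in T$, or that $\zeta_s>0$ for some $s\in\hat S\setminus T$ adjacent to $T$. Then $T$ is spherical.*

*Proof.* Let $\zeta'$ be the part of $\zeta$ supported on $T$. In both cases $(\zeta',\alpha_t)\ge0$ for $t\in T$. In (a), the Gram matrix of $T$ has nonnegative inverse, so $\zeta'\ge0$. In (b), one of these inequalities is strict. The least eigenvalue $\epsilon$ of the Gram matrix has a positive eigenvector $v$, by Perron–Frobenius. Then $\epsilon\sum_t v_t\zeta_t=(\zeta',v)>0$, so $\epsilon>0$. ∎

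### Unfolding

Let $\Omega=\prod_e\{1,\dots,m_e-1\}$, where $e$ ranges over the pairs with $3\le m_e<\infty$. Define a graph $Q$ on $\hat S\times\Omega$ as follows.

- If $e=\{s,t\}$ is such a pair, join $(s,a)$ to $(t,b)$ when $|a_e-b_e|=1$ and all other coordinates agree.
- If $m_{st}=\infty$, join $(s,a)$ to $(t,a)$ by two edges.

Let $n_{ij}$ be the number of edges between $i$ and $j$. A vertex $i=(s,a)$ has *type* $\tau(i)=s$ and weight $\delta_i=\prod_e\sin(\pi a_e/m_e)>0$. For $t\ne s$,
$$\sum_{\tau(j)=t}n_{ij}\delta_j=2\cos(\pi/m_{st})\,\delta_i.\tag{2.1}$$

In the Weyl group $W_Q$, let $\tilde s$ be the product of the commuting simple reflections of type $s$. By (2.1), the linear map $\alpha_i\mapsto\delta_i\alpha_{\tau(i)}$ intertwines $\tilde s$ and $s$. So a word in the $\tilde s$ sends $\alpha_i$ to a positive root exactly when the corresponding element of $W$ sends $\alpha_{\tau(i)}$ to a positive root. It follows that $s\mapsto\tilde s$ defines a homomorphism $w\mapsto\tilde w$ from $W$ to $W_Q$, taking reduced words to reduced words.

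### The preprojective algebra

Let $\Lambda$ be the completed preprojective algebra of $Q$ over $\mathbb C$, with vertex idempotents $e_i$ and simple left modules $L_i$. Let $\mathcal D$ be the derived category of complexes of left $\Lambda$-modules with finite-dimensional total cohomology. The letters $M,N$ denote finite-dimensional modules, and tensor products are over $\Lambda$.

Each component of $Q$ contains a double edge, so none is Dynkin. We use the following standard results; see [BIRS, §III.1].

**(F1)** $\operatorname{Hom}(E,F)\cong\operatorname{Hom}(F,E[2])^*$ for $E,F\in\mathcal D$. There are projective resolutions
$$0\to\Lambda e_i\to\bigoplus_j(\Lambda e_j)^{n_{ij}}\to\Lambda e_i\to L_i\to0,$$
and similarly for right modules.

**(F2)** Put $I_i=\Lambda(1-e_i)\Lambda$. For a reduced word $(i_1,\dots,i_n)$ in $W_Q$, the ideal $I=I_{i_1}\cdots I_{i_n}$ depends only on the element represented, and $I\cong I_{i_1}\otimes^{\mathbf L}\cdots\otimes^{\mathbf L}I_{i_n}$. It has finite codimension, and projective dimension at most one on each side. The functor $I\otimes^{\mathbf L}-$ is an autoequivalence of $\mathcal D$ with inverse $\mathbf R\!\operatorname{Hom}(I,-)$.

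For $w\in W$, let $I_w$ be the ideal attached to $\tilde w$. Then $I_s^2=I_s$ and $\Lambda/I_s=\bigoplus_{\tau(i)=s}L_i$. By (F2), $A$ acts on $\mathcal D$ by autoequivalences, defined up to isomorphism, with
$$\underline wE=I_w\otimes^{\mathbf L}E,\qquad \underline w^{-1}E=\mathbf R\!\operatorname{Hom}(I_w,E).$$
By (F1), $s$ acts on alternating sums of dimension vectors as $\tilde s$. Also, for $i\ne j$, the space $\operatorname{Hom}(L_i,L_j[k])$ vanishes unless $k=1$ and $n_{ij}>0$.

Put
$$[M]=\sum_i\delta_i\dim(e_iM)\,\alpha_{\tau(i)}\in V.$$
An object is *supported on* $T\subseteq\hat S$ if all composition factors of its cohomology have type in $T$. We write $\sup E$ and $\inf E$ for the highest and lowest degrees in which $E$ has cohomology.

**Lemma 2.2.** *Let $w\in W$, $T\subseteq S$ and $E\in\mathcal D$.*

(a) *If $g\in A_T$ and $\tau(j)\notin T$, then $e_jH^k(gE)\cong e_jH^k(E)$ for all $k$.*

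(b) *The object $\underline wM$ has cohomology in degrees $-1,0$, and $\underline w^{-1}M$ in degrees $0,1$. The module $I_w\otimes H^kE$ embeds in $H^k(\underline wE)$, with equality if $k\ge\sup E$. Moreover*
$$[I_w\otimes M]=w[M]+[\operatorname{Tor}_1(I_w,M)].$$

(c) *Every $M$ has a submodule $N$ with $I_w\otimes N=0$ and $\operatorname{Tor}_1(I_w,M/N)=0$. The object $\underline wL_i$ is concentrated in degree $-1$ if $\tau(i)\in D_R(w)$, and in degree $0$ otherwise. The object $\underline w^{-1}L_i$ is concentrated in degree $1$ if $\tau(i)\in D_L(w)$, and in degree $0$ otherwise.*

(d) *If $m_{st}<\infty$ and $E$, $s^{-1}E$, $t^{-1}E$ have no cohomology in positive degrees, then neither does $\Delta_{\{s,t\}}^{-1}E$.*

(e) *If $s^nE\cong E$ for some $n\neq0$, then $sE\cong E$.*

(f) *$\operatorname{Hom}(\underline wL_i,L_j[k])\cong\operatorname{Hom}(\underline{w^{-1}}L_j,L_i[k])$.*

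*Proof.* Part (a) holds because $e_jI_s=e_j\Lambda$ when $\tau(j)\ne s$. Part (b) follows from (F2) and truncation.

(c) Apply $\underline w^{-1}$ to the truncation triangle of $\underline wM$. This gives a triangle $N\to M\to N'$ with $N$ in degrees $-1,0$ and $N'$ in degrees $0,1$. The long exact sequence shows that $N$ and $N'$ are modules, and they have the required properties. If $M$ is simple, one of them vanishes. So $\underline wL_i$ is concentrated in one degree, which is determined by the sign of $w\alpha_{\tau(i)}$. The argument for $\underline w^{-1}L_i$ is symmetric.

(d) Put $M=H^0E$. The only possible cohomology of $\underline w^{-1}E$ in positive degree is
$$\operatorname{Ext}^1(I_w,M)=\operatorname{Ext}^2(\Lambda/I_w,M)=\operatorname{Hom}(M,\Lambda/I_w)^*.$$
So $M$ has no simple quotient of type $s$ or $t$. For $w\in W_{\{s,t\}}$, the module $\Lambda/I_w$ is supported on $\{s,t\}$, and hence the displayed space vanishes.

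(e) If $\tau(i)=s$, then $sL_i=L_i[1]$. Thus $\dim\operatorname{Hom}(L_i,E[k])$ is periodic in $k$, and therefore zero. Hence $\mathbf R\!\operatorname{Hom}(\Lambda/I_s,E)=0$, which gives $E\cong s^{-1}E$.

(f) The left side is dual to $H^{-k}(L_j^*\otimes^{\mathbf L}I_w\otimes^{\mathbf L}L_i)$. Apply the anti-automorphism of $\Lambda$ that fixes the $e_i$ and exchanges opposite arrows. It takes $I_w$ to $I_{w^{-1}}$. ∎

## 3. Equivariant descent

Let $\mathcal G$ be the graph whose vertices are the right cosets $A_Tg$ with $T\subseteq S$ spherical, with $A_{T-t}g$ joined to $A_Tg$ for $t\in T$. We call $T$ the type of $A_Tg$. The graph is connected, and $A$ acts on it on the right.

Fix $E\in\mathcal D$ and put
$$K=\{g\in A:H^k(gE)=0\text{ for all }k>0\},\qquad x(g)=[H^0(gE)]\quad(g\in K).$$
Assume $K\ne\emptyset$. By Lemma 2.2, $A^+K=K$, and $x_s$ is constant on $K\cap A_Tg$ for $s\in\hat S\setminus T$.

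A *cell* is a vertex of $\mathcal G$ that meets $K$. Let $\mathcal G(E)$ be the full subgraph on the cells. For a cell $c=A_Tg$ with $g\in K$, let $y(c)\in V$ be the unique vector with
$$y_s(c)=x_s(g)\quad(s\notin T),\qquad (y(c),\alpha_t)=0\quad(t\in T).$$
It is nonnegative by Lemma 2.1(a). The *height* of $c$ is
$$\operatorname{ht}(c)=\sum_{s\in S}y_s(c).$$
The coordinates of $x$ are nonnegative integer combinations of the $\delta_i$, and those outside $S$ are constant. Hence only finitely many heights lie below any given bound.

### Inside one cell

Fix a cell $c$ of type $T$. Its *facets* are the cells $v=A_{T-t}g$ with $t\in T$ and $g\in K\cap c$. Put
$$f(v)=x_t(g)-y_t(c).$$
We call $v$ negative, zero or nonpositive according to the sign of $f(v)$.

The vector $\zeta=y(v)-y(c)$ is supported on $T$, is orthogonal to $\alpha_u$ for $u\in T-t$, and has $\zeta_t=f(v)$. In particular $(\zeta,\zeta)=f(v)\,(y(v),\alpha_t)$. With Lemma 2.1(a), this shows that
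$$f(v),\quad \operatorname{ht}(v)-\operatorname{ht}(c),\quad (y(v),\alpha_t)\quad\text{have the same sign.}\tag{3.1}$$
If they vanish, then $y(v)=y(c)$.

Two facets *meet* if they have a common element in $K$. A *chain* is a sequence of facets in which consecutive terms meet.

**Proposition 3.1.** *Suppose that $c$ has a negative facet.*

1. *Any two negative facets are joined by a chain of negative facets.*
2. *Every zero facet meets a negative facet.*
3. *Some negative facet is fixed by every $z\in A$ with $zE\cong E$ and $cz=c$.*

*Proof.* **Step 1: common lower bounds.** We show that for $b_1,b_2\in K\cap c$ there is $b\in K\cap c$ with $b_1,b_2\in A_T^+b$.

Write $g=a_1b_1=a_2b_2$ with $a_i\in A_T^+$. Let $a$ be the least common multiple of $a_1,a_2$ for the prefix order. Let $P$ be the set of prefixes $a'$ of $a$ with $a'^{-1}g\in K$. It is finite, closed under prefixes, and contains $a_1$ and $a_2$. If $a's,a't\in P$, then $a'\Delta_{\{s,t\}}\in P$ by Lemma 2.2(d). Thus the moves $a'\to a's$ within $P$ are terminating and locally confluent. By Newman's diamond lemma, $P$ has a greatest element, which must be $a$. Take $b=a^{-1}g$.

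**Step 2: apartments.** Let $V_T$ be the Euclidean space spanned by the $\alpha_t$ with $t\in T$. Let $(\omega_t)$ be the dual basis and $C=\sum_t\mathbb R_{\ge0}\omega_t$. For $g\in K\cap c$, put $\xi(g)=x(g)-y(c)\in V_T$.

For $\theta\in C$, let $J=\{t\in T:(\theta,\alpha_t)=0\}$. The *point* $[\theta,g]$ is the pair $(\theta,A_Jg)$. Its norm is $|\theta|$, and its *vertices* are the facets $A_{T-t}g$ with $t\in T\setminus J$. We identify such a facet with $[\omega_t,g]$ and extend $f$ to points by
$$f[\theta,g]=(\theta,\xi(g)).$$
This is a positive linear combination of the values of $f$ at the vertices.

For $b\in K\cap c$, define
$$\iota_b(w^{-1}\theta)=[\theta,\underline wb]\qquad(w\in W_T,\ \theta\in C).$$
This is well defined on $V_T$, since $A_J\underline w$ depends only on $W_Jw$. Call its image the *apartment of $b$*, and put $f_b=f\circ\iota_b$. We claim that
$$f_b(\eta)=\max_N\,(\eta,\ \xi(b)-[N]),\tag{3.2}$$
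where $N$ ranges over the submodules of $M=H^0(bE)$ supported on $T$. Indeed,
$$x(\underline wb)=[I_w\otimes M]\ge[I_w\otimes(M/N)]\ge w[M/N].$$
Equality holds for the submodule of Lemma 2.2(c), which is supported on $T$ by Lemma 2.2(a). Subtracting the $W_T$-invariant vector $y(c)$ and pairing with $\theta$ gives (3.2). In particular, $f_b$ is convex.

A polygonal path between two facets in $\{f_b<0\}$ gives a chain of negative facets. To see this, subdivide it into pieces lying in closed chambers, and choose a negative vertex of each subdivision point. In the same way, a path in $\{f_b\le0\}\setminus\{0\}$ gives a chain of nonpositive facets.

**Step 3: folding.** For $s\in T$ and $(\eta,\alpha_s)\ge0$, we have
$$\iota_{sb}(\eta)=\iota_b(s\eta),\qquad f_{sb}(\eta)\le f_{sb}(s\eta).\tag{3.3}$$
To prove this, write $\eta=w^{-1}\theta$ with $w\alpha_s>0$. Then $\iota_{sb}(\eta)$ and $\iota_b(s\eta)$ both equal $[\theta,\underline wsb]$, while $\iota_{sb}(s\eta)=[\theta,\underline ws^2b]$. The surjection $I_s\otimes I_s\to I_s$ gives $x(\underline ws^2b)\ge x(\underline wsb)$.

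**Proof of (1).** By convexity, the negative facets of one apartment are joined by chains of negative facets. By (3.3), if the apartment of $sb$ has a negative facet, then it shares a negative facet with the apartment of $b$. Iterate this and use Step 1.

**Proof of (2).** We use induction on $|T|$. Let $v=A_{T-t}g$ be a zero facet and $v'=A_{T-t'}g'$ a negative facet, with $g,g'\in K$.

Suppose $T=\{s\}$. The facets are the elements of $K\cap c$. For each such $b$, convexity gives $f(b)+f(sb)\ge0$, and (3.3) gives $f(s^2b)\ge f(sb)$. So the values at any two distinct facets have nonnegative sum, and $v,v'$ cannot both exist.

Suppose $T$ is disconnected. Write $T=T_1\sqcup T_2$, where $T_1$ is the component of $t$, and write $g'=g_1g_2g$ with $g_i\in A_{T_i}$. Since $g_1$ and $g_2$ commute, Lemma 2.2(a) shows that $g_1g$ and $g_2g$ lie in $K$. If $t'\in T_2$, then $g_2g\in v\cap v'$. If $t'\in T_1$, apply induction to the cell $A_{T_1}g$. Its vector $y$ agrees with $y(c)$ on $T_1$, so it has the zero facet $A_{T_1-t}g$ and the negative facet $A_{T_1-t'}g_1g$.

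Now suppose $T$ is connected and $|T|\ge2$. Let $\eta$ represent a nonpositive facet in the apartment of $sb$, with $(\eta,\alpha_s)<0$. By (3.3), $s\eta$ represents a nonpositive facet that also lies in the apartment of $b$. We claim that $\eta$ and $s\eta$ are joined by a path in $\{f_{sb}\le0\}\setminus\{0\}$.

The straight segment works unless $\eta$ is proportional to $\alpha_s$. In that case $f_{sb}(\pm\alpha_s)\le0$. So $(\alpha_s,[N])=0$ for every $N$ in formula (3.2) for $sb$. Applying this along a composition series, we see that no such $N$ has a composition factor of type $s$. Hence $f_{sb}(-\omega_s)=-f_{sb}(\omega_s)$, and one of $\pm\omega_s$ lies in $\{f_{sb}\le0\}$. It is not proportional to $\alpha_s$, because $s$ has a neighbour in $T$. A detour through it proves the claim.

By the claim and Step 1, a chain of nonpositive facets leads from $v$ into the apartment of some $b$ that contains a negative facet. There $\{f_b\le0\}$ is convex with nonempty interior, in dimension at least two, so it remains connected when $0$ is removed. Thus some chain of nonpositive facets $v=v_0,\dots,v_n$ ends at a negative facet.

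Take a shortest such chain, and suppose $n\ge2$. Then $y(v_{n-1})=y(c)$. The facets $v_{n-2}$ and $v_n$ meet $v_{n-1}$, and determine a zero facet and a negative facet of the cell $v_{n-1}$. By induction, there are $g''\in K\cap v_{n-2}\cap v_{n-1}$ and $u\in T$ with $x_u(g'')<y_u(c)$. So $v_{n-2}$ meets a negative facet of $c$, contradicting minimality.

**Proof of (3).** Consider the function $\phi=f+\frac12|\cdot|^2$ on points. The function $\phi\circ\iota_b$ is strictly convex and tends to infinity, so it has a unique minimizer $\eta_b$.

Write $\iota_b(\eta_b)=[\theta,g]$. Differentiating along the face of $C$ containing $\theta$ gives
$$f(A_{T-t}g)=-(\theta,\omega_t)\le0\qquad(t\in T\setminus J).$$
Since $f$ takes finitely many nonpositive values on facets, these equations leave finitely many possibilities for $\theta$. The minimum is $-\frac12|\theta|^2$. Every point lies in an apartment, so $\phi$ attains a global minimum.

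By (3.3) and uniqueness, $(\eta_{sb},\alpha_s)\ge0$. So the minimizing point of the apartment of $sb$ lies in the apartment of $b$. By Step 1, any two global minimizers lie in one apartment, and hence coincide.

The global minimum is negative, so the minimizer has a negative vertex. An element $z$ as in (3) acts on points by $[\theta,g]\mapsto[\theta,gz]$ and preserves $\phi$. It therefore fixes the minimizer and each of its vertices. ∎

### Lowering paths

**Theorem 3.2.** *Any two cells are joined in $\mathcal G(E)$ by a path whose heights do not exceed the larger of their two heights. Every cell $c$ of non-minimal height has a neighbour of smaller height that is fixed by every $z\in A$ with $zE\cong E$ and $cz=c$.*

*Proof.* Let $c=A_Tg$ and $y=y(c)$. By Lemma 2.1(b), the set $T\cup\{s\in S:(y,\alpha_s)>0\}$ is spherical. By (3.1), the lower neighbours of $c$ are its negative facets and the cells $A_{T+s}g$ with $(y,\alpha_s)>0$. We need two facts.

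*(I) Any two lower neighbours of $c$ are joined by a path strictly below $\operatorname{ht}(c)$.*

By Proposition 3.1(1), it suffices to treat two distinct lower neighbours sharing an element $g\in K\cap c$. Each is obtained by adding a generator to $T$ or removing one. Making both changes gives a cell $c''=A_{T''}g$ adjacent to both. The vector $y-y(c'')$ is nonzero, is nonnegative outside $T''$, and pairs nonnegatively with $\alpha_t$ for $t\in T''$. Lemma 2.1(a) gives $\operatorname{ht}(c'')<\operatorname{ht}(c)$.

*(II) Let $c\subset c'$ be adjacent cells of equal height. If one has a lower neighbour, then both do, and these can be chosen adjacent.*

Let $T\subset T'$ be the types. We have $y(c)=y(c')=y$. If $(y,\alpha_s)>0$ for some $s\in S$, add $s$ to both types. Otherwise one of the two cells has a negative facet. Then $x_t(g)<y_t$ for some $g\in K\cap c$ and $t\in T$. This is immediate if that cell is $c$, and follows from Proposition 3.1(2) if it is $c'$. Use $A_{T-t}g$ and $A_{T'-t}g$.

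Now take a path whose maximal height exceeds the heights of its ends. By (I) and (II), each maximal subpath at that height can be replaced by a strictly lower one. Repetition terminates. This proves the first assertion for two cells in the same component.

To prove connectedness, consider
$$\mathcal G(E)\subseteq\mathcal G(E[1])\subseteq\mathcal G(E[2])\subseteq\cdots,$$
whose union is $\mathcal G$. We claim that for $k\ge1$,
$$\mathcal G(E[k-1])\text{ is the set of cells of height zero in }\mathcal G(E[k]).\tag{3.4}$$
One inclusion is clear. Conversely, let $A_Tg$ have height zero, where $\sup(gE)\le k$. Since $K\ne\emptyset$, Lemma 2.2(a) shows that $H^k(gE)$ is supported on $S$. It is then supported on $T$. By Lemma 2.2(b,c), $H^k(\Delta_TgE)=0$. This proves (3.4).

Any two cells of $\mathcal G(E)$ are joined in some $\mathcal G(E[k])$. Lowering the path for $k,k-1,\dots,1$ in turn moves it into $\mathcal G(E)$.

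Finally, let $c$ have non-minimal height. Join it to a lower cell by a path of heights at most $\operatorname{ht}(c)$. Applying (II) along the initial level segment shows that $c$ has a lower neighbour. A neighbour containing $c$ is fixed by every element that fixes $c$. If the neighbour is a facet, use Proposition 3.1(3). ∎

For each $s\in S$, choose any vertex $i_s$ of $Q$ of type $o_s$. For $Y\subseteq S$, put
$$E_Y=\bigoplus_{s\in S\setminus Y}L_{i_s}.$$
Each summand is fixed by $A_Y$, since $i_s$ has no neighbour of type in $Y$.

**Corollary 3.3.** *Let $Y,U\subseteq S$.*

(a) *Every vertex $c$ of $\mathcal G$ is joined to a coset contained in $A_Y$ by a path fixed pointwise by $\{z\in A_Y:cz=c\}$.*

(b) *$gE_Y\cong E_Y$ if and only if $g\in A_Y$.*

(c) *If $gE_Y$ is supported on $U\cup(\hat S\setminus S)$, then $g\in A_UA_Y$.*

*Proof.* In $\mathcal G(E_Y)$, the cell $\{1\}$ has height zero. Every cell of height zero has $y=[E_Y]$. Since $([E_Y],\alpha_t)<0$ for $t\in S\setminus Y$, its type is contained in $Y$. By Theorem 3.2 it is joined to $\{1\}$ through such cells, so it is contained in $A_Y$. Applying this to $\{g\}$ gives (b).

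For (a), choose $k\ge0$ with $c\in\mathcal G(E_Y[k])$. Descend to height zero through the invariant neighbours of Theorem 3.2. By (3.4) we can repeat this for $k-1,\dots,0$. The last cell lies in $A_Y$.

For (c), start this path at $\{g\}$. We show that it stays in $A_Ug$. This is clear when we pass to a facet. When we add a generator $s$, we have $(y,\alpha_s)>0$, and so $y_s>0$. Hence $g'E_Y$ has a composition factor of type $s$ for some $g'\in A_Ug$. Lemma 2.2(a) forces $s\in U$. Therefore $A_Ug$ meets $A_Y$. ∎

## 4. Proof of Theorem A

The implications (3)⇒(1)⇒(2) and, for spherical $X$, (1)⇒(4) are clear. When the ambient group is spherical, (4)⇒(3) is Godelle's theorem [G1, Proposition 2.1, with Lemma 4.1 and Theorem 0.5].

**(2)⇒(1).** If $gs^ng^{-1}\in A_Y$, then $s^n$ fixes $g^{-1}E_Y$. By Lemma 2.2(e), so does $s$. Corollary 3.3(b) gives $gsg^{-1}\in A_Y$.

**(4)⇒(3).** The element $z=g\Delta_X^kg^{-1}\in A_Y$ fixes $c_0=A_Xg^{-1}$. By Corollary 3.3(a), there is a path $c_0,\dots,c_n$ fixed by $z$, with $c_n\subseteq A_Y$. Let $T_i$ be the type of $c_i$. We show by induction that
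$$c_i=A_{T_i}r_ig^{-1},\qquad r_i\in\mathrm{Rib}(X,X_i),\qquad X_i\subseteq T_i.$$
Take $r_0=1$. If $c_i\subset c_{i+1}$, keep the same ribbon. Otherwise $c_{i+1}=A_{T_{i+1}}ar_ig^{-1}$ with $a\in A_{T_i}$. Since $z$ fixes this coset,
$$a\Delta_{X_i}^ka^{-1}=ar_i\Delta_X^kr_i^{-1}a^{-1}\in A_{T_{i+1}}.$$
Godelle's theorem in $A_{T_i}$ gives $a\in A_{T_{i+1}}r$, with $r\in\mathrm{Rib}(X_i,X_{i+1})$ and $X_{i+1}\subseteq T_{i+1}$. Put $r_{i+1}=rr_i$.

At the end, $r_ng^{-1}\in A_Y$ and $X_n\subseteq Y$. This is (3).

**(1)⇒(3).** Write $X=X'\sqcup X''$, where $X'$ is the union of the spherical components. Let $J$ be a component of $X''$. For $u\in S\setminus Y$, the object $F=g^{-1}L_{i_u}$ is fixed by $A_X$. For $s\in J$ and every $k$, Lemma 2.2(b) gives
$$[H^kF]=[H^k(sF)]\ge s[H^kF].$$
So $([H^kF],\alpha_s)\ge0$. By Lemma 2.1(b), $F$ has no composition factor whose type is outside $J$ and adjacent to $J$.

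There are no extensions in any degree between simples at distinct non-adjacent vertices. Hence $F$ is the direct sum of an object supported on $J$ and an object supported outside $J$. But $F$ is indecomposable, and has the composition factor $L_{i_u}$ by Lemma 2.2(a). So the first summand is zero. Also $o_u$ is not adjacent to $J$, which means $u\notin J$.

It follows that $X''\subseteq Y$, and that $g^{-1}E_Y$ is supported on $U\cup(\hat S\setminus S)$, where
$$U=\{s\in S:m_{st}=2\text{ for all }t\in X''\}\supseteq X'.$$
By Corollary 3.3(c), $g\in A_Yg'$ with $g'\in A_U$. Then $g'A_{X'}g'^{-1}\subseteq A_{Y\cap U}$. Apply (4)⇒(3) in $A_U$. We get $g'\in A_{Y\cap U}r$, where $r$ is a ribbon of $A_U$ from $X'$ to some $Z'\subseteq Y\cap U$. For $B\subseteq U$ and $t\in U$, we have $r_{B,t}=r_{B\cup X'',t}$. Thus $r\in\mathrm{Rib}(X,Z'\cup X'')$, which proves (3).

**The remaining assertions.** An element commensurating $A_X$ satisfies (2) with $Y=X$. So it lies in $A_X\mathrm{Rib}(X,X)$, which is contained in $N_A(A_X)$.

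Finally, suppose $gXg^{-1}=Y$. By (3), $g=ar$ with $r\in\mathrm{Rib}(X,Y)$, $a\in A_Y$ and $aYa^{-1}=Y$. Write $a=\prod a_J$ over the components $J$ of $Y$. Each $a_J$ permutes $J$ by conjugation.

If $J$ is spherical, then $a_J$ is a power of the elementary ribbon $\Delta_J$. If $J$ is not spherical, the image $w$ of $a_J$ in $W_J$ permutes the simple roots up to sign. The sign is constant because $J$ is connected, and positive because $W_J$ is infinite. Hence $w=1$, and $a_J$ is central in $A_J$. Theorem B, whose proof does not use this section, gives $a_J=1$. Therefore $g\in\mathrm{Rib}(X,Y)$. ∎

## 5. Proof of Theorem B

Assume that $S$ is connected and $W$ is infinite. Let $Q_0$ be a component of the subgraph of $Q$ on $S\times\Omega$. By (2.1), a vertex of type $s$ has a neighbour of each type adjacent to $s$. So all types in $S$ occur in $Q_0$. Choose the vertices $i_s$ of Section 3 adjacent to $Q_0$.

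Let $\mathcal D_0$ consist of the objects whose cohomology has only composition factors $L_i$ with $i\in Q_0$. It is $A$-invariant, because $s^{\pm1}L_i$ involves only $i$ and its neighbours of type $s$. Put $G=\bigoplus_{i\in Q_0}L_i$.

### 5.1. A metric on $A$

For nonzero $E,F\in\mathcal D_0$, let $\mu(E,F)$ be the least $k$ with $\operatorname{Hom}(E,F[k])\ne0$, or $+\infty$ if there is none. This is $A$-invariant. Write $H^+E$ and $H^-E$ for the highest and lowest nonzero cohomology modules. Truncation gives
$$\mu(E,F)\ge\inf F-\sup E,\quad\text{with equality iff }\operatorname{Hom}(H^+E,H^-F)\ne0.\tag{5.1}$$
In particular, $\mu(G,F)=\inf F$ and $\mu(E,G)=-\sup E$. For $g,h\in A$, put $\mu(g,h)=\mu(gG,hG)$ and
$$d(g,h)=-\mu(g,h)-\mu(h,g)=\sup(g^{-1}hG)-\inf(g^{-1}hG).$$
Applying (5.1) to $a^{-1}gG$ and $a^{-1}hG$ gives
$$\mu(g,h)\ge\mu(g,a)+\mu(a,h).\tag{5.2}$$

**Lemma 5.1.** *The function $d$ is a left-invariant metric on $A$.*

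*Proof.* It remains to show that $d(1,g)=0$ implies $g=1$. In that case $gG$ and $g^{-1}G$ are concentrated in opposite degrees. So a shift of $g$ is an autoequivalence of the category of modules in $\mathcal D_0$, and permutes the simples. Replacing $g$ by its inverse if necessary, we have $gL_i\cong L_{\sigma(i)}[k]$ for $i\in Q_0$, where $\sigma$ is a permutation and $k\ge0$.

Let $F=gL_{i_s}$. Its cohomology contains $L_{i_s}$ once, in degree zero, and all other composition factors come from $Q_0$. For $j\in Q_0$,
$$\operatorname{Hom}(F,L_j[n])=0\ \text{ unless }n=1+k,\qquad \operatorname{Hom}(L_j,F[n])=0\ \text{ unless }n=1-k.$$
Hence $\sup F=0$, and $M=H^0F$ has no quotient $L_j$ with $j\in Q_0$.

Suppose $k>0$. Then $\operatorname{Ext}^1(M,L_j)$ vanishes, since it embeds in $\operatorname{Hom}(F,L_j[1])$. By (F1),
$$2\dim e_jM-\sum_in_{ij}\dim e_iM\ge0\qquad(j\in Q_0).$$
Summing with weights $\delta_j$ over each type gives $([M],\alpha_t)\ge0$ for all $t\in S$. Since $[M]_{o_s}>0$, Lemma 2.1(b) makes $S$ spherical, a contradiction.

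So $k=0$. Then also $\inf F=0$, and $M$ has no submodule $L_j$ with $j\in Q_0$. Thus $L_{i_s}$ is both the top and the socle of $M$. It occurs only once, so $F\cong L_{i_s}$. This holds for all $s$, and Corollary 3.3(b) with $Y=\emptyset$ gives $g=1$. ∎

### 5.2. A mixing sequence

A sequence $(w_1,\dots,w_p)$ in $W\setminus\{1\}$ is *normal* if $D_L(w_n)=D_R(w_{n+1})$ for $1\le n<p$. It goes *from $t$ to $u$* if $D_R(w_1)=\{t\}$ and $D_L(w_p)=\{u\}$. Its *product* is $\underline{w_p}\cdots\underline{w_1}$. Its *reverse* $(w_p^{-1},\dots,w_1^{-1})$ is again normal.

**Proposition 5.2.** *Fix $s\in S$. There is a normal sequence from $s$ to $s$, of some length $p\ge1$, whose product $\gamma$ has the following properties for $i,j\in Q_0$.*

(a) *If neither $i$ nor $j$ has type $s$, then $L_j$ is a quotient of $H^0(\gamma L_i)$.*

(b) *If both have type $s$, then $L_j$ is a submodule of $H^{-p}(\gamma L_i)$.*

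*Proof.* For $w\in W$ and $i,j\in Q_0$, write $i\to j$ in either of two cases:

- $L_j$ is a quotient of $H^0(\underline wL_i)$;
- $L_j$ is a submodule of $H^{-1}(\underline wL_i)$.

Every $i$ has a successor. By (F1), the two cases say that $\operatorname{Hom}(\underline wL_i,L_j[k])\ne0$ for $k=0$ and $k=3$ respectively. By Lemma 2.2(f), replacing $w$ by $w^{-1}$ reverses the arrows of each kind. By Lemma 2.2(c), an arrow of the first kind has $\tau(i)\notin D_R(w)$ and $\tau(j)\notin D_L(w)$. An arrow of the second kind has $\tau(i)\in D_R(w)$ and $\tau(j)\in D_L(w)$.

For a normal sequence, compose these relations. Normality ensures that consecutive arrows have the same kind. Since $I_w\otimes-$ is right exact and $\operatorname{Tor}_1(I_w,-)$ is left exact, it suffices to find a sequence from $s$ to $s$ with $i\to j$ for all pairs in (a) and (b).

Call a normal sequence from $t$ to $t$ *reflexive* if $i\to i$ for all $i$. For example, the one-term sequence $(t)$ is reflexive. Write $i\sim_tj$ if $i\to j$ for some reflexive sequence from $t$ to $t$. Reversal and concatenation show that $\sim_t$ is an equivalence relation, and that one reflexive sequence realizes all equivalent pairs. So we must show that the classes of $\sim_s$ are the set of vertices of type $s$ and its complement.

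If a normal sequence goes from $t$ to $u$ and has $i\to j$ and $i'\to j'$, then
$$i\sim_ti'\iff j\sim_uj'.\tag{5.3}$$
For the backward implication, follow the sequence, then a reflexive sequence at $u$, then the reverse. The forward implication is symmetric.

We need three computations. Each concerns a word with distinct letters, so its descents can be read off from the commutations among the letters.

**(i)** *If $\tau(i)$ is not a letter of $w$, then $i\to i$.* Indeed, $I_w\otimes L_i$ maps onto $I_wL_i=L_i$.

**(ii)** *Let $w=vt$, where $v$ is a product of distinct neighbours of $t$. If $i,j$ are adjacent, $\tau(i)$ is a letter of $v$, and $\tau(j)=t$, then $i\to j$.*

The module $M=I_t\otimes L_i$ is an extension of $L_i$ by $N=\bigoplus_{\tau(l)=t}L_l^{n_{il}}$. Since $I_tM=M$, its only simple quotient is $L_i$. Multiplication by $I_u$ removes the part of type $u$ from the top of a module. So $I_vM=N$, and $I_v\otimes M$ maps onto $L_j$.

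Here $D_R(w)=\{t\}$. Taking all neighbours of $t$ in $v$ and using the reflexive sequence $(w,w^{-1})$, we obtain:
$$\text{two vertices with a common neighbour of type $t$ are $\sim_t$-equivalent.}\tag{5.4}$$

**(iii)** *Let $t_0,\dots,t_k$ be a simple path in the Coxeter graph, with $k\ge1$, and let $w=t_k\cdots t_0$. Then $(w)$ goes from $t_0$ to $t_k$. If a path in $Q_0$ leads from $i$ of type $t_0$ to $j$ of type $t_k$, and its types form a subsequence of $t_0,\dots,t_k$, then $i\to j$.*

We have $\underline wL_i=M[1]$, where $M=I_{t_k}\otimes M'$ and $M'=t_{k-1}\cdots t_1L_i$ is a module. The dimension of $e_jM$ is the coefficient of $\alpha_j$ in $\tilde t_k\cdots\tilde t_1\alpha_i$, which counts the paths described. The module $M'$ has no factor of type $t_k$. So the part of $M$ of type $t_k$ is the kernel of $M\to M'$, and is a semisimple submodule. It contains $L_j$.

*Vertices not of type $s$.* Let $i,i'$ be adjacent, with types $t,t'\ne s$. Take a shortest path $s=u_0,\dots,u_k$ from $s$ to $\{t,t'\}$, say with $u_k=t$. By (i) and (ii), the normal sequence $(u_1u_0,\dots,u_ku_{k-1})$ has $i'\to i'$ and $i\to j$, where $j$ is a neighbour of $i$ of type $u_{k-1}$. By (5.4), $j\sim_ti'$. So $i\sim_si'$ by (5.3).

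The graph $Q_0$ is connected, and no two vertices of type $s$ are adjacent. With (5.4), it follows that all vertices not of type $s$ are $\sim_s$-equivalent.

*Vertices of type $s$.* Let $\Pi_t$ be the set of $\sim_t$-classes of vertices of type $t$. By (5.3), a normal sequence from $t$ to $u$ induces a bijection $\Pi_t\to\Pi_u$. For adjacent $t,u$, let $\beta_{ut}$ be the bijection induced by $(ut)$. By (iii), it sends the class of a vertex to the class of any neighbour of type $u$. In particular, $\beta_{tu}=\beta_{ut}^{-1}$.

Let $t_0,\dots,t_k,t_0$ be a simple cycle. By (iii), the bijection induced by $(t_k\cdots t_0)$ equals both $\beta_{t_kt_{k-1}}\cdots\beta_{t_1t_0}$ and $\beta_{t_kt_0}$. So the maps $\beta$ compose to the identity around every simple cycle, and hence around every closed walk. A path in $Q_0$ between two vertices of type $s$ projects to a closed walk. Its ends are therefore equivalent. ∎

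### 5.3. The axis

Extend the sequence of Proposition 5.2 periodically to $(w_n)_{n\in\mathbb Z}$. Define $\gamma_0=1$ and $\gamma_n=\underline{w_n}\gamma_{n-1}$ for all $n$, so that $\gamma_{n+p}=\gamma_n\gamma$. Put $D_n=D_L(w_n)=D_R(w_{n+1})$. Thus $D_n=\{s\}$ when $p$ divides $n$.

For nonzero $E\in\mathcal D_0$, put $E_n=\gamma_nE$. At *step $n$*, from $E_{n-1}$ to $E_n$, each of $\sup$ and $\inf$ either stays constant or drops by one. Lemma 2.2(b,c) and tensor–Hom adjunction give four facts.

- **(S1)** If $\sup$ is constant at step $n$, then $H^+E_n=I_{w_n}\otimes H^+E_{n-1}$ has no simple quotient of type in $D_n$.
- **(S2)** If $H^+E_n$ has a simple quotient of type outside $D_n$, then $I_{w_{n+1}}\otimes H^+E_n\ne0$, so $\sup$ is constant at step $n+1$.
- **(S3)** If $\inf$ is constant at step $n+1$, then $H^-E_n=\operatorname{Hom}(I_{w_{n+1}},H^-E_{n+1})$ has no simple submodule of type in $D_n$.
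- **(S4)** If $H^-E_n$ has a simple submodule of type outside $D_n$, then $\operatorname{Hom}(I_{w_n},H^-E_n)\ne0$, so $\inf$ is constant at step $n$.

Consequently there are $n_+(E),n_-(E)\in\mathbb Z\cup\{\pm\infty\}$ such that
$$\sup\text{ drops at step }n\iff n\le n_+(E),\qquad \inf\text{ drops at step }n\iff n>n_-(E).\tag{5.5}$$

**Lemma 5.3.** *Let $m\in p\mathbb Z$, and let $E,F\in\mathcal D_0$ be nonzero. If one of $n_+(E),n_-(F)$ is less than $m$ and the other is greater than $m+p$, then*
$$\mu(E,F)=\inf F_m-\sup E_m.$$

*Proof.* In either case, $\inf F_n-\sup E_n$ is constant for $m\le n\le m+p$. By (5.1), it suffices to find a nonzero map $H^+E_{m+p}\to H^-F_{m+p}$.

Suppose $n_+(E)<m$ and $n_-(F)>m+p$. Choose a simple quotient $L_i$ of $H^+E_m$ and a simple submodule $L_j$ of $H^-F_{m+p}$. By (S1) and (S3), neither has type $s$. Proposition 5.2(a) gives
$$H^+E_{m+p}=H^0(\gamma H^+E_m)\twoheadrightarrow H^0(\gamma L_i)\twoheadrightarrow L_j\hookrightarrow H^-F_{m+p}.$$

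Suppose $n_-(F)<m$ and $n_+(E)>m+p$. Choose a simple submodule $L_i$ of $H^-F_m$ and a simple quotient $L_j$ of $H^+E_{m+p}$. By (S4) and (S2), both have type $s$. Proposition 5.2(b) gives
$$H^+E_{m+p}\twoheadrightarrow L_j\hookrightarrow H^{-p}(\gamma L_i)\hookrightarrow H^{-p}(\gamma H^-F_m)=H^-F_{m+p}.$$
In both cases the composite is nonzero. ∎

Put $q_n=\gamma_n^{-1}$ and $\lambda=\{q_n:n\in\mathbb Z\}\subseteq A$. The $q_n$ are distinct, since their exponent sums are distinct. Also $\gamma q_{n+p}=q_n$. Let $\pi(g)$ be the set of points of $\lambda$ nearest to $g$ for the metric $d$. The distance between two sets means the minimum distance between their points.

**Proposition 5.4.**

(a) *$d(q_m,q_n)=|m-n|$, and each $\pi(g)$ is an interval of diameter at most $2p$.*

(b) *If $d(\pi(g),\pi(h))>2p$, then*
$$d(g,h)=d(g,\lambda)+d(\pi(g),\pi(h))+d(\lambda,h).$$
*Moreover $d(g,h)=d(g,q_n)+d(q_n,h)$ for every $q_n$ between $\pi(g)$ and $\pi(h)$.*

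(c) *If $d(q_m,g)+d(g,q_n)=|m-n|$, then $g\in\lambda$.*

*Proof.* Let $E=gG$ and $n_\pm=n_\pm(E)$. Then $d(q_n,g)=\sup E_n-\inf E_n$. By (5.5), this function of $n$ has slope $-1$ up to $\min(n_+,n_-)$, is constant up to $\max(n_+,n_-)$, and has slope $1$ afterwards.

(a) Suppose that $[m,m+p]$, with $m\in p\mathbb Z$, lies strictly between $n_+$ and $n_-$. Lemma 5.3 with $F=E$ gives $d(q_m,g)=-\mu(E,E)=0$. Then also $d(q_{m+1},g)=0$, contradicting Lemma 5.1. The two numbers cannot both be $+\infty$ or both be $-\infty$, since $d\ge0$. So they are finite and $|n_+-n_-|\le2p$. The set $\pi(g)$ is the interval between them. For $g=q_k$ we must have $n_+=n_-=k$, which gives the distance formula.

(b) Choose $m\in p\mathbb Z$ with $[m,m+p]$ strictly between the two intervals. Apply Lemma 5.3 to $(gG,hG)$ and to $(hG,gG)$, and add. This gives $d(g,h)=d(g,q_m)+d(q_m,h)$. Both assertions now follow from the slopes described above.

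(c) Assume $m\le n$. By (5.5) and the last sentence of the proof of (a), $\mu(q_m,q_n)=0$ and $\mu(q_n,q_m)=m-n$. So (5.2) gives
$$0\ge\inf E_m-\sup E_n,\qquad m-n\ge\inf E_n-\sup E_m.$$
By hypothesis their sum is an equality, so both are equalities. Let $k_\pm$ be the point of $[m,n]$ nearest to $n_\pm$. By (5.5),
$$\sup E_m-\sup E_n=k_+-m,\qquad \inf E_m-\inf E_n=n-k_-.$$
Adding these and using the two equalities gives $k_+=k_-=:k$. Then
$$\sup E_k=\sup E_n=\inf E_m=\inf E_k,$$
so $g=q_k$. ∎

### 5.4. An action on a quasi-tree

Let $\mathbf Y=\{g\lambda:g\in A\}$, and call its members *lines*. For a line $\nu$, let $\pi_\nu$ be the nearest-point projection to $\nu$. Proposition 5.4 holds for every line, by translation. Put
$$d_\nu(\nu_1,\nu_2)=\operatorname{diam}\bigl(\pi_\nu(\nu_1)\cup\pi_\nu(\nu_2)\bigr),\qquad \kappa=p^2+6p,\qquad\Theta=3\kappa+4p.$$
We verify the projection axioms of Bestvina, Bromberg and Fujiwara [BBF].

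**(P0)** *If $\nu\ne\nu'$, then $\operatorname{diam}\pi_\nu(\nu')\le\kappa$.*

We may assume $\nu=\lambda$. At most $p$ lines contain any given point, because the lines through $1$ are the $\gamma_n\lambda$, and $\gamma_{n+p}\lambda=\gamma_n\lambda$.

Suppose the diameter exceeds $\kappa$. Then $d(\pi(g),\pi(h))>p^2+2p$ for some $g,h\in\nu'$. By Proposition 5.4(b) for $\lambda$ and Proposition 5.4(c) for $\nu'$, the line $\nu'$ contains a segment $q_n,\dots,q_{n+p^2}$. The $p+1$ lines $\gamma^k\nu'$, for $0\le k\le p$, all contain $q_n$. So $\gamma^k\nu'=\nu'$ for some $1\le k\le p$. The translates of the segment under $\langle\gamma^k\rangle$ cover $\lambda$. Hence $\lambda\subseteq\nu'$, and so $\lambda=\nu'$.

For the other two axioms we use the following consequence of Proposition 5.4(b), applied to $g$ and a nearest point of $\nu'$:
$$d(\pi_\nu(g),\pi_\nu(\nu'))>2p\quad\Longrightarrow\quad d(g,\nu')>d(g,\nu).\tag{5.6}$$

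**(P1)** *For distinct lines $\nu_1,\nu_2,\nu_3$, the numbers $d_{\nu_1}(\nu_2,\nu_3)$ and $d_{\nu_2}(\nu_1,\nu_3)$ cannot both exceed $\Theta$.*

Otherwise, for $g\in\nu_3$, (P0) and (5.6) would give both $d(g,\nu_2)>d(g,\nu_1)$ and $d(g,\nu_1)>d(g,\nu_2)$.

**(P2)** *Given $\nu_1,\nu_2$, only finitely many other lines $\nu$ satisfy $d_\nu(\nu_1,\nu_2)>\Theta$.*

Fix $g\in\nu_1$ and $h\in\nu_2$. For such a line $\nu$, we have $d(\pi_\nu(g),\pi_\nu(h))>\kappa+4p$. By Proposition 5.4(b), $d(g,\nu)+d(h,\nu)\le d(g,h)$. For any line $\nu'\ne\nu$, the set $\pi_\nu(\nu')$ is at distance greater than $2p$ from $\pi_\nu(g)$ or from $\pi_\nu(h)$. So by (5.6), the pair of integers $(d(g,\nu),d(h,\nu))$ determines $\nu$. There are finitely many such pairs.

Now regard each line as the set of integer points in a copy of $\mathbb R$. By [BBF, Theorems A and B], axioms (P0)–(P2) give a quasi-tree $\mathcal C$ with an isometric $A$-action and the following properties. It contains disjoint, isometrically embedded copies of these real lines, which $A$ permutes as it does in $\mathbf Y$. Nearest-point projections in $\mathcal C$ between distinct lines have uniformly bounded diameter.

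The element $\gamma$ translates $\lambda$ by $p$, so it is loxodromic on $\mathcal C$. Fix $\varepsilon>0$, and suppose that $g$ moves each of the points $q_0$ and $\gamma^nq_0$ of $\lambda\subset\mathcal C$ by at most $\varepsilon$. Then the projection of $g\lambda$ to $\lambda$ has diameter at least $np-4\varepsilon$. For $n$ sufficiently large, depending only on $\varepsilon$, this forces $g\lambda=\lambda$. The stabilizer of $\lambda$ acts freely on its integer points, since these are elements of $A$. So there are only finitely many such $g$.

Thus $\gamma$ is a loxodromic element satisfying the weak proper discontinuity (WPD) condition. The group $A$ is not virtually cyclic, since a two-generator standard parabolic subgroup is free of rank two or contains $\mathbb Z^2$. A group that is not virtually cyclic and acts on a hyperbolic space with a loxodromic WPD element is acylindrically hyperbolic [Os, Theorem 1.2].

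Finally, let $z\in A$ have a finite conjugacy class. For each $g$, it commutes with a nonzero power of $g\gamma g^{-1}$. So $zg\lambda$ is at finite Hausdorff distance from $g\lambda$. By (P0), $z$ preserves every line. It acts on $\lambda$ as a translation, because it commutes with a nontrivial translation. Since $A$ is not virtually cyclic, there is a line $\nu\ne\lambda$. Then $z$ preserves the bounded nonempty set $\pi_\lambda(\nu)$, so the translation is trivial. Hence $zq_0=q_0$ and $z=1$. ∎
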